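\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\supp}{supp}

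\begin{document}
\title{Quantitative localization of the fundamental class and $L^2$-Betti numbers under a scalar curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A conjecture that goes back to Gromov bounds the $L^2$-Betti numbers of a closed aspherical manifold by its volume, assuming only a lower bound for the scalar curvature. The analogous statements are known for Ricci curvature and for macroscopic scalar curvature. We show that, after a deformation of the metric, the fundamental class of a manifold localizes to a controlled number of balls. From this we deduce the conjecture, in all dimensions and without a spin condition, for manifolds with sofic (for instance, residually finite) fundamental group. The same bound holds for the growth of mod $p$ homology and of torsion in finite covers.
\end{abstract}

\tableofcontents

\section{Introduction}

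In 1986, Gromov conjectured that the simplicial volume of a closed manifold with scalar curvature $\Sc_g\ge-1$ is at most a dimensional multiple of its volume \cite[3.A]{Gromov86}. He later asked whether the simplicial volume of an aspherical manifold controls its $L^2$-Betti numbers \cite{Gromov93}. Together these suggest the following statement; see \cite{BraunSauer}.

\begin{conjecture}\label{con}
For every $n$ there is a constant $C_n$ such that every closed aspherical Riemannian $n$-manifold $(M,g)$ with $\Sc_g\ge-1$ satisfies
\[
b_k^{(2)}(M)\le C_n\vol(M,g)\qquad\text{for all }k.
\]
\end{conjecture}

Here $b_k^{(2)}(M)$ is the $k$-th $L^2$-Betti number of the universal cover. The alternating sum of these numbers is $\chi(M)$, so the conjecture contains an inequality of Gauss--Bonnet type in every dimension.

With Ricci curvature in place of scalar curvature, this is a theorem of Gromov and Sauer \cite{Gromov99,Sauer09}. Building on work of Guth \cite{Guth11}, Braun and Sauer \cite{BraunSauer} proved it under an upper bound for the volumes of unit balls in the universal cover. Sauer \cite{Sauer16} bounded homology growth under the same hypothesis. Scalar curvature does not control the volumes of balls of a fixed radius, and even the expected bound on volume entropy fails \cite{KSX}.

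For scalar curvature itself, the recent progress concerns the real simplicial volume $\|M\|$. Ma, Wang, Xie, Yu and Zhu \cite{MWXYZ} showed that it vanishes if $\Sc_g\ge0$ and the universal cover is spin. The conjecture of 1986 was then settled in \cite{OAIvolume}. We write $\Sc_g^-=\max\{0,-\Sc_g\}$.

\begin{theorem}[OpenAI, 2026]\label{thm OAI}
Every closed oriented Riemannian manifold of dimension $n\ge3$ satisfies $\|M\|\le C_n\int_M(\Sc_g^-)^{n/2}\,d\vol_g$.
\end{theorem}

Theorem \ref{thm OAI} provides fundamental cycles whose real coefficients have a small sum. Such cycles may involve a huge number of simplices, and it is the number of simplices that bounds Betti numbers. As far as we know, Gromov's question on passing from one to the other is open. In this paper we construct integral cycles with few simplices directly.

Our starting point is the proof by Hochs and Wang \cite{HochsWang} of a noncompact version of Gromov's band-width inequality \cite{Gromov18}. They localize an index class to a neighborhood of a hypersurface whose size is controlled. We localize the fundamental class itself, to a neighborhood of universal size of the set where scalar curvature fails to be positive. Theorem \ref{thm loc} says that, for a large parameter $t$, the metric can be enlarged so that
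\begin{itemize}
\item the fundamental class is carried by $O(t^{n/2}\vol)$ balls of bounded radius;
\item on these balls there is a partition of unity with Lipschitz constant $O(t^{-1/2})$.
\end{itemize}
A random choice of vertices, guided by the partition of unity, then removes the factor $t^{n/2}$. This leads to our main result, which is part of Theorem \ref{thm main} below.

\begin{theorem}\label{thm intro}
Let $(M,g)$ be a closed aspherical Riemannian manifold of dimension $n\ge3$ with sofic fundamental group. Then
\[
|\chi(M)|\le\sum_kb_k^{(2)}(M)\le C_n\int_M(\Sc_g^-)^{n/2}\,d\vol_g .
\]
\end{theorem}

Residually finite groups and amenable groups are sofic. We do not prove Conjecture \ref{con} for non-sofic groups. The underlying geometric statement, Theorem \ref{thm cycle}, has no hypothesis on the fundamental group.

The idea of deforming a metric along graphs, one coordinate of a partition of unity at a time and with a fixed measure, is taken from \cite{OAIvolume}. An inequality similar to Proposition \ref{prop expand}(a) is proved there for measured families, without the terms $|\II|^2$ and $D$. Those terms let us apply the Michael--Simon inequality, on which the localization rests. We prove everything that we need about these deformations. The only recent result used without proof is the spectral Urysohn width theorem of the preprint \cite{OAIspectral}, stated as Theorem \ref{thm width}.

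\section{Fundamental cycles with few simplices}

\subsection{Bounded geometry and Rips complexes}

Throughout, $n\ge3$. A class $\cB$ of closed, connected, oriented Riemannian $n$-manifolds has \emph{bounded geometry} if its members have a common positive lower bound for the injectivity radius, and common bounds for the curvature tensor and each of its covariant derivatives.

\begin{definition}
The \emph{Rips complex} $P_R(S)$ of a metric space $S$ is the simplicial complex whose simplices are the finite subsets of $S$ of diameter at most $R$.
\end{definition}

Let $(X,g_0)\in\cB$. Sending a singular simplex of diameter at most $R$ to its vertices is a chain map. We write $[X]_R\in H_n(P_R(X);\Z)$ for the resulting image of the fundamental class. We denote distances and closed balls for $g_0$ by $d_0$ and $B_r(x)$, and put
\[
\cW=\int_Xe^{-\Sc_{g_0}/2}\,d\vol_{g_0}.
\]

The letters $C$ and $c$ denote positive constants that depend only on $n$, while $C_\cB$ may also depend on $\cB$. A function on $X$ is \emph{controlled} if each of its $C^k$-norms for $g_0$ is bounded in terms of $\cB$ and the numerical parameters of the construction. A metric is controlled if it and its inverse are, and a measure is controlled if the logarithm of its density is. All parameters will eventually be fixed in terms of $\cB$.

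\subsection{The main results}

\begin{theorem}\label{thm cycle}
There is a constant $C_n$ with the following property. For every class $\cB$ of bounded geometry there is an $R>0$ such that, for all $(X,g_0)\in\cB$, the class $[X]_R$ is represented by an integral cycle involving at most $C_n\cW$ distinct simplices.
\end{theorem}

Thus the bounds on the geometry affect only the size of the simplices. Their number is governed by scalar curvature alone.

\begin{theorem}\label{thm main}
There is a constant $C_n$ with the following property. Let $(M,g)$ be a closed aspherical Riemannian $n$-manifold, and let $\mathcal E=\int_M(\Sc_g^-)^{n/2}\,d\vol_g$.
\begin{enumerate}
\item Suppose that $M$ is oriented, and let $\varepsilon>0$. There is an $\ell>0$ such that every connected $N$-sheeted cover $X\to M$ without noncontractible loops of length at most $\ell$ satisfies, for every field $\F$,
\[
\dim H_*(X;\F)+\log|\tors H_*(X;\Z)|\le C_n(\mathcal E+\varepsilon)N.
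\]
\item If $\pi_1(M)$ is sofic, then $\sum_kb_k^{(2)}(M)\le C_n\mathcal E$.
\end{enumerate}
\end{theorem}

\begin{example}
Let $M$ be closed and aspherical, with sofic fundamental group. By the $L^2$-index theorem \cite{Atiyah}, the Euler characteristic and the signature of $M$ are at most $\sum_kb_k^{(2)}(M)$ in absolute value. Suppose that one of them is nonzero. Then every metric with $\Sc_g\ge-1$ has volume at least $1/C_n$. Applying Theorem \ref{thm main} to Yamabe metrics shows that the Yamabe invariant of $M$ is at most $-C_n^{-2/n}$.
\end{example}

Both theorems are proved in Section \ref{sec proofs}. Until then we fix $\cB$ and $(X,g_0)\in\cB$.

\section{Weighted scalar curvature}

We collect three ways to deform a metric with a measure: changing the measure, stretching across level sets, and passing to a graph.

\subsection{Changing the measure}

Let $g$ be a metric and $m$ a smooth positive measure on $X$, and write $d\vol_g=e^f\,dm$. Following Perelman \cite{Perelman}, put
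\[
\Sc(g,m)=\Sc_g+2\Delta f-|\nabla f|^2,\qquad\text{and let}\qquad \cR(g,m)=\Sc(g,m)-2f.
\]
Here $\Delta=\dv\nabla$. We write $\dv_m$ for the divergence with respect to $m$, and $\Delta_m=\dv_m\nabla$. The substitution $\varphi=e^{-f/2}\rho$ shows that
\begin{equation}\label{eq form}
-4\Delta+\Sc_g\ge\Sc(g,m)
\end{equation}
as quadratic forms. Let $\Xi(y)=y\log y-y+1$, and note that $\Xi(\rho^2)\ge(\rho-1)^2$.

\begin{lemma}\label{lem weight}
For every smooth function $G$ there is a smooth $\rho>0$ such that $m'=\rho^2m$ satisfies $\cR(g,m')=\cR(g,m)-G$ and
\begin{equation}\label{eq mass}
\int\bigl(4|\nabla\rho|^2+G\rho^2+2\Xi(\rho^2)\bigr)dm=2\bigl(m(X)-m'(X)\bigr).
\end{equation}
Moreover $m'(X)\le\int e^{-G/2}dm$. If $g$, $m$ and $G$ are controlled, then so is $m'$.
\end{lemma}

\begin{proof}
We have $\Sc(g,m')=\Sc(g,m)-4\Delta_m\rho/\rho$. So we must solve
\[
-4\Delta_m\rho+G\rho+2\rho\log\rho^2=0.
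\]
The constants $\min e^{-G/4}$ and $\max e^{-G/4}$ are a subsolution and a supersolution. So there is a solution between them, and elliptic estimates control it. Multiplying the equation by $\rho$ gives \eqref{eq mass}. The bound on $m'(X)$ follows from $Gy+2\Xi(y)\ge2-2e^{-G/2}$.
\end{proof}

\subsection{Stretching across level sets}

Let $p$ be a smooth function and $s=|\nabla p|$. Where $s>0$, let $\nu=\nabla p/s$ and $H=\dv_m\nu$. Let $A$ and $\nabla^\top$ be the second fundamental form and the gradient of the level sets. A dot denotes $\partial_\nu$. For a function $0\le k<1$, define a metric $g_k\ge g$ by $g_k^{-1}=g^{-1}-k\,\nu\otimes\nu$.

\begin{lemma}\label{lem stretch}
We have $\Sc(g_k,m)-\Sc(g,m)=\dv_m\bigl((2kH+\dot k)\nu\bigr)+Q(k)+Q_2(k)$, where
\begin{align*}
Q(k)&=k(|A|^2-H^2)-\dot kH+\langle\nabla^\top\log s,\nabla^\top k\rangle,\\
Q_2(k)&=\frac{\dot k^2}{4(1-k)}+\frac{k\langle\nabla^\top\log s,\nabla^\top k\rangle}{1-k}-\frac{|\nabla^\top k|^2}{4(1-k)^2}.
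\end{align*}
\end{lemma}

\begin{proof}
Let $\Sigma$ be a level set, and $H_0=H+\dot f$ its mean curvature. The Gauss and Riccati equations, and the splitting of the Laplacian, give
\begin{align*}
\Sc_g&=\Sc_\Sigma-2s\Delta_\Sigma(1/s)-|A|^2-H_0^2-2\dot H_0,\\
\Delta f&=\Delta_\Sigma f-\langle\nabla^\top\log s,\nabla^\top f\rangle+\ddot f+H_0\dot f.
\end{align*}
With $m_\Sigma=s^{-1}e^{-f}\vol_\Sigma$, it follows that
\[
\Sc(g,m)=\Sc(g|_\Sigma,m_\Sigma)-|\nabla^\top\log s|^2-|A|^2-H^2-2\dot H.
\]
Passing to $g_k$ leaves $g|_\Sigma$ and $m_\Sigma$ unchanged. It multiplies $s$, $\nu$ and $A$ by $\omega=\sqrt{1-k}$, and replaces $H$ by $\omega H+\dot\omega$. So $\Sc(g_k,m)-\Sc(g,m)$ equals
\begin{equation}\label{eq raw}
k(|A|^2+H^2+2\dot H)+2\dot kH+\ddot k+\dot\omega^2+|\nabla^\top\log s|^2-|\nabla^\top\log(\omega s)|^2.
\end{equation}
Expanding the divergence in the statement gives the same expression.
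\end{proof}

\subsection{Graphs}

For a smooth function $v$, put $W=\sqrt{1+|\nabla v|^2}$ and $\xi=\nabla v/W$. The graph of $v$ has the metric $g'=g+dv^2$, with inverse $g^{-1}-\xi\otimes\xi$. If $m$ is kept fixed, then $f$ increases by $\log W$. Let $\II_v$ be the second fundamental form of the graph. The next inequality comes from the Schoen--Yau identity \cite{SY81}, in the weighted form used in \cite{OAIvolume}.

\begin{lemma}\label{lem graph}
We have $\Sc(g',m)-\Sc(g,m)\ge|\II_v|^2+(\dv_m\xi)^2+2\xi(\dv_m\xi)$.
\end{lemma}

\begin{proof}
By continuity it is enough to work where $\nabla v\neq0$. Take $p=v$, $s=\tan\theta$ and $k=\sin^2\theta$. Then $g_k=g'$, $\xi=\nu\sin\theta$, and \eqref{eq raw} becomes
\[
(\dv_m\xi)^2+2\xi(\dv_m\xi)+|A|^2\sin^2\theta+\dot\theta^2+(1+W^2)|\nabla^\top\theta|^2.
\]
On the other hand, $|\II_v|^2=|A|^2\sin^2\theta+\dot\theta^2\cos^2\theta+2|\nabla^\top\theta|^2$.
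\end{proof}

\begin{lemma}\label{lem solve}
For $\lambda>0$ and smooth $u$, the equation $\dv_m\xi=\lambda(v-u)$ has a smooth solution with $\min u\le v\le\max u$. If $g$, $m$ and $u$ are controlled, then so is $v$.
\end{lemma}

\begin{proof}
The bounds on $v$ follow from the maximum principle. At a maximum of $|\nabla v|$, the Bochner formula gives $\xi(\dv_m\xi)\le-(\mathrm{Ric}+\nabla^2f)(\xi,\xi)$. Hence
\[
\max|\nabla v|\le\max|\nabla u|+\lambda^{-1}\max|\mathrm{Ric}+\nabla^2f|.
\]
So the equation is uniformly elliptic along solutions. Its linearization is invertible because $\lambda>0$. The continuity method and the usual interior estimates \cite{GT} complete the proof.
\end{proof}

\section{A partition of unity dominated by scalar curvature}

We construct a partition of unity whose energy density is at most $\cR(g,m)$, at the price of a dimensional factor in the total mass. The metric is chosen so that stretching can hardly reduce the mass any further. This property substitutes for a lower Ricci bound in a gradient estimate of Bakry--Ledoux type \cite{BakryLedoux}.

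\subsection{Statement of the result}

Let $I\subset X$ be a maximal $1$-separated set for $d_0$. We give $\R^I$ the Euclidean norm, and differentials of maps to $\R^I$ the Hilbert--Schmidt norm.

\begin{definition}
A \emph{partition of radius $R$} is a smooth map $\Psi=(\psi_i)\colon X\to\R^I$ with $|\Psi|=1$, $\psi_i\ge0$ and $\supp\psi_i\subset B_R(i)$.
\end{definition}

Fix a controlled partition $\Psi_*$ of radius $2$, and $L=L(\cB)\ge1$ with $|d\Psi_*|_{g_0}\le L$. Fix a smooth nonincreasing function $\zeta$ that is $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. For a smooth map $w\colon X\to\R^I$ with nonnegative entries, define
\[
\cN(w)=\frac{w+\zeta(4|w|-1)\Psi_*}{\bigl|w+\zeta(4|w|-1)\Psi_*\bigr|}.
\]
The denominator is at least $\max\{|w|,\zeta(4|w|-1)\}\ge1/2$. So for every metric $g\ge g_0$,
\begin{equation}\label{eq N}
|d\cN(w)|\le C|dw|+L,\qquad\text{and}\qquad|d\cN(w)|\le\frac{|dw|}{|w|}\quad\text{where }|w|\ge\tfrac34.
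\end{equation}

\begin{proposition}\label{prop seed}
For every $t_0\ge1$ there are a controlled metric $g_1\ge g_0$, a controlled measure $m$, and a partition $\Psi_0$ of radius $R_0=R_0(\cB,t_0)\ge2$, such that
\[
\cR(g_1,m)=t_0|d\Psi_0|_{g_1}^2\qquad\text{and}\qquad m(X)\le C(n,t_0)\,\cW.
\]
\end{proposition}

\subsection{A gradient estimate}

Given $(g,m)$ and $\delta>0$, write $\bar h=\delta(\delta-\Delta_m)^{-1}h$.

\begin{lemma}\label{lem gradient}
Let $q\ge1$, $0<\delta\le1$ and $\eta>0$. Let $\mathcal F$ be a family of uniformly controlled functions $h$ with $1/q\le h\le2$ and $|dh|_{g_0}\le2/\delta$. There are controlled $g\ge g_0$ and $m$, with $\cR(g,m)=0$ and $m(X)\le\cW$, such that the following holds. For each $h\in\mathcal F$ there are a controlled function $p\colon X\to[1/q,2]$ and a Lipschitz function $\chi\colon X\to[0,1]$ with $|\nabla p|\le11p^{2/3}$ on $\{\chi>0\}$, and
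\begin{equation}\label{eq small}
\int\Bigl((1-\chi)^2+|\nabla\chi|^2+\chi^2(p-\bar h)^2+\chi^2|\nabla(p-\bar h)|^2\Bigr)dm\le\eta\cW.
\end{equation}
\end{lemma}

\begin{proof}
In this proof, $C'$ denotes constants depending only on $n$, $q$ and $\delta$. We choose $\Lambda$ large and then $\varepsilon$ small, in terms of $n$, $q$, $\delta$ and $\eta$.

\emph{Step 1: choice of the metric.} Consider pairs $(g,m)$ with $g\ge g_0$, $\cR(g,m)=0$ and $m(X)\le\cW$. Lemma \ref{lem weight}, applied to $(g_0,\vol_{g_0})$ and $G=\Sc_{g_0}$, gives a first such pair. For any such pair and $h\in\mathcal F$, Lemma \ref{lem solve} with $u=\varepsilon h$ and $v=\varepsilon p$ gives a solution $p\colon X\to[1/q,2]$ of
\begin{equation}\label{eq p}
\dv_m(\nabla p/W)=\Pi:=\delta(p-h),\qquad W=\sqrt{1+\varepsilon^2s^2},\quad s=|\nabla p|.
\end{equation}
Put
\[
\sigma=s-10p^{2/3},\quad\gamma=1-\zeta(1+q\sigma),\quad\hat\gamma=\gamma\,\zeta(s/\Lambda),\quad k=1-W^{-2}+\varepsilon^2\sqrt\Lambda\,s\hat\gamma.
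\]
Then $1/q\le s\le2\Lambda$ on $\supp\hat\gamma$. Elsewhere $g_k$ is the graph metric of $\varepsilon p$, so $g_k$ is smooth. Let $G=\cR(g_k,m)$. Lemma \ref{lem weight} gives $\rho$ with $\cR(g_k,\rho^2m)=0$.

If for some $h$ the mass of $\rho^2m$ is less than $m(X)-\varepsilon^2\cW$, replace $(g,m)$ by $(g_k,\rho^2m)$ and repeat. This stops after at most $\varepsilon^{-2}$ steps, so the final pair is controlled. By \eqref{eq mass}, it satisfies, for every $h\in\mathcal F$,
\begin{equation}\label{eq stationary}
\int\bigl(4|d\rho|_{g_k}^2+G\rho^2+2\Xi(\rho^2)\bigr)dm\le2\varepsilon^2\cW.
\end{equation}

\emph{Step 2: the graph part of $G$.} Let $G_0=\cR(g+\varepsilon^2dp^2,m)$ and $\II=\II_{\varepsilon p}$. Note that $W-W^{-1}=\varepsilon^2s^2/W\ge2\log W$. By Lemma \ref{lem graph} and the bound on $dh$,
\[
G_0\ge|\II|^2+\delta(W-W^{-1})-2\log W-C'\varepsilon^2.
\]
Choose $W_*=W_*(\delta)\ge2$ such that $\delta(W-W^{-1})\ge2\log W$ for $W\ge W_*$, and let $\zeta_*=\zeta(W/W_*)$. Then $G_0\ge|\II|^2-\zeta_*\varepsilon^2s^2/W-C'\varepsilon^2$. For $Z_0=3\zeta_*\varepsilon^2p\nabla p/W$, equation \eqref{eq p} gives
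\[
3\zeta_*\varepsilon^2s^2/W\le\dv_mZ_0+C'\varepsilon^2+C'\varepsilon|\II|,\qquad|Z_0|_{g_k}\le C'\varepsilon.
\]
Since $|\II|\ge\varepsilon|\nabla^2p|/W^3$, we conclude that
\begin{equation}\label{eq G0}
G_0\ge\tfrac13\varepsilon^2\bigl(|\nabla^2p|^2+s^2\bigr)1_{\{s\le2\Lambda\}}-C'\varepsilon^2-\dv_mZ_0.
\end{equation}

\emph{Step 3: the rest of $G$.} Write $\equiv$ for equality up to terms $\dv_mZ+E$, where $Z$ and $E$ are supported in $\supp\hat\gamma$ and
\[
|Z|\le C_\Lambda(1+|\nabla^2p|),\qquad|E|\le C_\Lambda\varepsilon^2(1+|\nabla^2p|^2).
\]
Here $C_\Lambda$ depends only on $n$, $q$, $\delta$ and $\Lambda$. On $\supp\hat\gamma$, both $k$ and $1-W^{-2}$ are $O(\varepsilon^2)$, and their gradients and $\Delta_mp-\Pi$ are $O(\varepsilon^2)(1+|\nabla^2p|)$. As $Q$ is linear and $Q_2$ is at least quadratic, Lemma \ref{lem stretch} gives
\[
\varepsilon^{-2}\Lambda^{-1/2}(G-G_0)\equiv Q(s\hat\gamma)-s\hat\gamma.
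\]
From $\Delta_mp=sH+\dot s$ we get
\[
Q(s\hat\gamma)=s\hat\gamma\bigl(|A|^2+|\nabla^\top\log s|^2\bigr)+\langle\nabla\hat\gamma,\nabla s\rangle-\Delta_mp\,\dv_m(\hat\gamma\nu).
\]
We drop the first term, which is nonnegative, and substitute $s=\sigma+10p^{2/3}$ in the second. What remains of $Q(s\hat\gamma)-s\hat\gamma$ is
\[
\equiv\langle\nabla\hat\gamma,\nabla\sigma\rangle+\hat\gamma\Bigl(\tfrac{20}9p^{-4/3}s^2-\tfrac{20}3p^{-1/3}\Pi+\dot\Pi-s\Bigr).
\]
On $\supp\hat\gamma$ we have $s\ge10p^{2/3}$ and $p\le2$. So the first term in the parentheses is at least $\max\{222,13s\}$. The second is at least $-11$, and $\dot\Pi\ge-2$. Hence the sum in parentheses is at least $1$. With $\gamma'=d\gamma/d\sigma\ge0$, we also have
\[
\langle\nabla\hat\gamma,\nabla\sigma\rangle\ge\zeta(s/\Lambda)\gamma'|\nabla\sigma|^2-C'\Lambda^{-1}\bigl(|\nabla^2p|^2+s^2\bigr)1_{\{s\le2\Lambda\}}.
\]

\emph{Step 4: the cutoff.} Insert Steps 2 and 3 in \eqref{eq stationary}, and integrate the divergences by parts. They cost at most
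\[
\int\Bigl(2|d\rho|_{g_k}^2+C'\varepsilon^2\rho^2+C_\Lambda\varepsilon^4(1+|\nabla^2p|^2)1_{\{s\le2\Lambda\}}\rho^2\Bigr)dm.
\]
For large $\Lambda$ and small $\varepsilon$, the first term of \eqref{eq G0} absorbs all errors involving $|\nabla^2p|^2$ or $s^2$. Using $\rho^2\le2+2\Xi(\rho^2)$, we obtain
\begin{multline}\label{eq gain}
\int\Bigl(\sqrt\Lambda\,\zeta(s/\Lambda)\bigl(\gamma+\gamma'|\nabla\sigma|^2\bigr)+|\nabla^2p|^21_{\{s\le2\Lambda\}}\Bigr)\rho^2dm\\
+\varepsilon^{-2}\int\bigl(|d\rho|^2_{g_k}+(\rho-1)^2\bigr)dm\le C'\cW.
\end{multline}
Testing \eqref{eq p} with $p$ gives $\int s^2W^{-1}dm\le C'\cW$, so $m\{s\ge\Lambda\}\le C'\Lambda^{-2}\cW$. Now set
\[
\chi=(1-\gamma)\,\zeta(s/\Lambda)\min\{\rho,1\}.
\]
Where $\chi>0$ we have $\sigma<1/q$, so $s\le11p^{2/3}$. By \eqref{eq gain},
\[
\int\bigl((1-\chi)^2+|\nabla\chi|^2\bigr)dm\le C'\Lambda^{-1/2}\cW.
\]
Finally, test $\dv_m(\nabla p/W-\nabla\bar h)=\delta(p-\bar h)$ with $\chi^2(p-\bar h)$, and use $|p-\bar h|\le2$. This bounds the last two terms of \eqref{eq small} by $C'\int|\nabla\chi|^2dm+C'\varepsilon^2\cW$.
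\end{proof}

\subsection{Proof of Proposition \ref{prop seed}}

For $i\in I$, let $d_i$ be a smoothing of $d_0(i,\cdot)$, at distance at most $1$ from it and with controlled derivatives. Put $h_i=e^{-ad_i}/\sum_je^{-ad_j}$. Balls in $X$ grow at most exponentially. So for large $a=a(\cB)$, and a suitable $\delta=\delta(\cB)\le1$,
\begin{equation}\label{eq source}
\sum_ih_ie^{d_0(i,\cdot)}\le C_\cB,\qquad|d\log h_i|_{g_0}\le1/\delta.
\end{equation}
Let $R$ be large. Split $I$ into $(2R+5)$-separated sets $I_1,\dots,I_q$, with $q=q(\cB,R)$. Apply Lemma \ref{lem gradient} to the functions
\[
h_J=\sum_{b\in J}\Bigl(\frac1q+\sum_{i\in I_b}h_i\Bigr),\qquad\emptyset\ne J\subset\{1,\dots,q\}.
\]
We get $(g,m)$ and functions $p_J$, $\chi_J$. Write $p_b$, $\chi_b$ if $J=\{b\}$. Below, $o(1)$ tends to $0$ as $\eta\to0$, with $\cB$, $t_0$ and $R$ fixed.

\emph{Energy.} The map $h\mapsto\bar h$ is linear. So by \eqref{eq small}, outside a set $E_1$ with $m(E_1)=o(1)\cW$, we have $|p_b-\bar h_{\{b\}}|=o(1)$, $\sum_bp_b\le3$ and
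\[
\Bigl|\nabla\sum_{b\in J}p_b\Bigr|\le12\Bigl(\sum_{b\in J}p_b\Bigr)^{2/3}\quad\text{for all }J.
\]
Given a unit vector $e$ and $y>0$, take $J=\{b:\partial_e\log p_b\ge y\}$. Then $\sum_{b\in J}p_b\le(12/y)^3$. Integration against $y\,dy$ gives
\begin{equation}\label{eq fisher}
\sum_b|\nabla p_b|^2/p_b\le C\quad\text{outside }E_1.
\end{equation}

\emph{Tails.} By the equation for $\bar h_i$ and \eqref{eq source},
\[
\int(\bar h_i-h_i)\log\frac{\bar h_i}{h_i}\,dm=-\frac1\delta\int\bar h_i\bigl\langle\nabla\log\bar h_i,\nabla\log\bar h_i-\nabla\log h_i\bigr\rangle dm\le\frac1{4\delta^3}\int\bar h_i\,dm.
\]
At each point $(h_i)$ and $(\bar h_i)$ are probability vectors. By Jensen's inequality, $\sum_ih_i\log(h_i/\bar h_i)\ge0$ and
\[
\sum_i\bar h_i\,d_0(i,\cdot)\le\sum_i\bar h_i\log(\bar h_i/h_i)+\log\sum_ih_ie^{d_0(i,\cdot)}.
\]
So the left side has integral at most $C_\cB\cW$, with $C_\cB$ independent of $R$. Hence $\sum_{i\in B_R(x)}\bar h_i(x)\ge9/10$ outside a set $E_2$ with $m(E_2)\le C_\cB\cW/R$. We fix $R$ so that $e^{t_0L^2}C_\cB/R\le1$.

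\emph{Large gradients.} Choose a controlled $\theta\colon X\to[0,1]$ that is $0$ where $\max_b|\nabla p_b|\le18$ and $1$ where $\max_b|\nabla p_b|\ge19$. Let $u$ minimize
\[
\int\bigl(|\nabla u|^2+u^2+\kappa\theta(2-u)^2\bigr)dm.
\]
Then $-\Delta_mu+u=\kappa\theta(2-u)$ and $0\le u\le2$. The equation shows that the minimum equals $2\int u\,dm$. Since $\theta\prod_b\chi_b=0$, comparison with $2-2\prod_b\chi_b$ gives $\int u\,dm=o(1)\cW$, uniformly in $\kappa$. The function $\theta$ equals $1$ on a ball of controlled radius around every point where $\max_b|\nabla p_b|\ge20$. By a local barrier, we can therefore choose $\kappa$, in terms of $\cB$ and the other parameters, so that $u\ge1$ at these points.

For a small constant $\alpha>0$, let $m_1=(1+u/\alpha)m$. Since $\Delta_mu\le u$,
\[
\cR(g,m_1)\ge|\nabla\log(u+\alpha)|^2-2.
\]
Let $\chi$ be a smooth function of $\log(u+\alpha)$, with values in $[0,1]$ and slope $O(1/|\log\alpha|)$, that is $1$ for $u\le\alpha$ and $0$ for $u\ge1$. Let $\zeta_i$ be a controlled cutoff that is $1$ on $B_R(i)$, is supported in $B_{R+2}(i)$, and has $|d\zeta_i|_{g_0}\le1$. Put
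\[
w_i=\chi\zeta_i\sqrt{p_b}\quad(i\in I_b),\qquad\Psi_0=\cN(w).
\]
This is a controlled partition of radius $R_0=R+2$. Fix $\alpha=\alpha(n,q,t_0)$ so small that the contribution of $d\chi$ to $t_0|d\Psi_0|^2$ in \eqref{eq N} is at most $|\nabla\log(u+\alpha)|^2$. Then $m_1-m$ has mass $o(1)\cW$, and $E_3=E_1\cup\{u\ge\alpha\}$ has $m_1(E_3)=o(1)\cW$.

Let $G=\cR(g,m_1)-t_0|d\Psi_0|^2$. Outside $E_2\cup E_3$ we have $|w|\ge3/4$. So by \eqref{eq N} and \eqref{eq fisher},
\[
-G\le\begin{cases}Ct_0&\text{outside }E_2\cup E_3,\\Ct_0+2t_0L^2&\text{on }E_2\setminus E_3,\\Ct_0q^2+2t_0L^2&\text{on }E_3.\end{cases}
\]
For small $\eta$ it follows that $\int e^{-G/2}dm_1\le C(n,t_0)\cW$. We take $g_1=g$, and apply Lemma \ref{lem weight} to $m_1$ and $G$ to obtain the measure. \qed

\section{Expanding the metric}

From now on, $g_1$, $m$ and $\Psi_0$ are as in Proposition \ref{prop seed}, for a large $t_0=t_0(n)$. We keep $m$ fixed and enlarge the metric by a sequence of graphs. The construction is a discrete form of the system $\partial_tg=\sum_id\psi_i^2$, $t\,\partial_t\Psi=\Delta_m\Psi+|d\Psi|^2\Psi$.

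\subsection{Statement of the result}

\begin{proposition}\label{prop expand}
There are an unbounded set of numbers $t$ and radii $R(t)=o(\log t)$, depending only on $\cB$, with the following property. For each such $t$ there are a smooth map $v\colon X\to\R^N$, a function $D\ge0$, a number $\beta\in[t/4,t]$, an orthogonal projection $U\colon X\to\R^I$ of $v$, and a partition $\Psi$ of radius $R(t)$, such that the metric $g$ and the second fundamental form $\II$ of the graph of $v$ in $(X,g_1)\times\R^N$ satisfy:
\begin{itemize}
\item[(a)] $\cR(g,m)+n\log t\ge|\II|^2+D-C$;
\item[(b)] at each point, $D\ge\frac18\log(t/t_0)$ or $g\ge(t/t_0)^{1/4}g_1$;
\item[(c)] $|\beta^{-1/2}U-\Psi|\le C\sqrt D/\log t$.
\end{itemize}
\end{proposition}

The coefficient $n$ in (a) is what produces the exponent $n/2$ in Theorem \ref{thm loc}. Part (b) will make the curvature of $g_1$ irrelevant.

\subsection{One round}

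Let $g\ge g_0$, let $\Psi$ be a partition of radius $R\ge2$, and let $t\ge t_0$. Let $\lambda$ be at least a large dimensional multiple of $L^2$, and put $\beta=t/\lambda$. We go through the indices $i\in I$ one at a time. Using the current metric, we solve
\[
\dv_m\xi_i=\lambda\bigl(v_i-\sqrt\beta\,\psi_i\bigr)
\]
by Lemma \ref{lem solve}, and then add $dv_i^2$ to that metric. Let $g'=g+\sum_idv_i^2$ be the result, and put $w=\beta^{-1/2}(v_i)_{i\in I}$. Its entries are nonnegative.

Let $\zeta_i$ be a cutoff that is $1$ on $B_R(i)$, is supported in $B_{R+2\lambda}(i)$, and has $|d\zeta_i|_{g_0}\le1/\lambda$. Put $\tilde w=(\zeta_iw_i)$. Then $\Psi'=\cN(\tilde w)$ is a partition of radius $R+2\lambda$. Let $t'=te^{1/\lambda}$, and define
\[
\Sigma(g,\Psi,t)=\cR(g,m)+n\log t-t|d\Psi|_g^2.
\]
Write the eigenvalues of $g'$ with respect to $g$ as $e^{y_1/\lambda},\dots,e^{y_n/\lambda}$, with $y_j\ge0$.

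\begin{lemma}\label{lem round}
Let $a=|w-\Psi|$. Then $|\Psi'-\Psi|\le8a$, and
\begin{multline*}
\Sigma(g',\Psi',t')-\Sigma(g,\Psi,t)\\
\ge\sum_i|\II_{v_i}|^2+\frac{t\lambda a^2}2+\frac1\lambda\sum_j\min\{(y_j-1)^2,1\}-\frac C{t\lambda}-\frac C{\lambda^2}.
\end{multline*}
\end{lemma}

\begin{proof}
We have $\sum_i\xi_i\otimes\xi_i=g^{-1}-g'^{-1}$ and $\beta\sum_idw_i^2=g'-g$. Hence
\[
Y:=t|dw|_{g'}^2=\lambda\sum_i|\xi_i|_g^2=\lambda\sum_j(1-e^{-y_j/\lambda}).
\]
Also $\sum_i(W_i-W_i^{-1})\ge2\sum_i\log W_i=\sum_jy_j/\lambda$, and
\[
2\xi_i(\dv_m\xi_i)=2\lambda(W_i-W_i^{-1})-2\lambda\sqrt\beta\,d\psi_i(\xi_i)\ge2\lambda(W_i-W_i^{-1})-t|d\psi_i|_g^2-\lambda|\xi_i|_g^2.
\]
Put $\Gamma=\sum_jy_j^2/(\lambda+y_j)$. The inequality $z-1+e^{-z}\ge z^2/(2+2z)$, for $z\ge0$, gives $2\sum_jy_j-2Y\ge\Gamma$. So by Lemma \ref{lem graph},
\begin{equation}\label{eq round}
\Sc(g',m)-Y\ge\Sc(g,m)-t|d\Psi|_g^2+\sum_i|\II_{v_i}|^2+t\lambda a^2+\Gamma.
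\end{equation}

Since $\psi_i=0$ wherever $\zeta_i\ne1$, we have $|\tilde w-\Psi|\le a$ and $|d\tilde w|_{g'}\le|dw|_{g'}+a/\lambda$. If $a\le1/4$, then $|\Psi'-\Psi|\le2a$, and \eqref{eq N} gives $|d\Psi'|^2\le(1+4a)|d\tilde w|^2$. If $a>1/4$, then $|\Psi'-\Psi|\le8a$ trivially, and $|d\Psi'|^2\le C|d\tilde w|^2+2L^2$. In both cases,
\[
t'|d\Psi'|^2_{g'}\le(1+\lambda^{-1}+C\lambda^{-2}+Ca)Y+CL^2ta^2.
\]
The last term is at most $t\lambda a^2/4$. From $Y\le\sum_j\min\{y_j,\lambda\}$ we get $Y^2\le2n\lambda\Gamma$. So $CaY\le t\lambda a^2/4+C\Gamma/t$. Finally, $2f-n\log t$ increases by $\sum_j(y_j-1)/\lambda$ in this round. With \eqref{eq round}, the increase of $\Sigma$ is therefore at least
\[
\sum_i|\II_{v_i}|^2+\frac{t\lambda a^2}2+\frac1\lambda\sum_j\Bigl[\Bigl(1-\frac Ct\Bigr)\frac{y_j^2}{1+y_j/\lambda}-2y_j+1-\frac{Cy_j}\lambda\Bigr].
\]
If $y_j\le10$, the bracket is at least $(y_j-1)^2-C/t-C/\lambda$. If $y_j\ge10$, then $y_j/(1+y_j/\lambda)\ge5$, and the bracket is at least $1$ because $t_0$ and $\lambda$ are large.
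\end{proof}

\subsection{Proof of Proposition \ref{prop expand}}

Start from $(g_1,\Psi_0,t_0)$, where $\Sigma\ge0$. Perform rounds $l=0,\dots,k-1$ with $\lambda_l=(l+l_*)^{2/3}$, for a large $l_*=l_*(\cB)$. We mark the data of round $l$ with the index $l$. Then $\log(t_l/t_0)=\sum_{j<l}1/\lambda_j$ is asymptotic to $3l^{1/3}$. So the radius of $\Psi_l$ is $O(l^{5/3})=O(\log^5t_l)$. Moreover,
\begin{equation}\label{eq sums}
\sum_l\lambda_l^{-2}\le C,\qquad\sum_{j\ge l}\frac1{t_j\lambda_j}\le\frac2{t_l},\qquad\frac{t_{l+1}-t_l}2\le\beta_l\le t_{l+1}-t_l.
\end{equation}
For large $k$, put $t=t_k$, $v=(\sqrt{\beta_l}\,w_l)_{l<k}$ and
\[
D=\sum_{l<k}\Bigl(\frac{t_l\lambda_la_l^2}2+\frac1{\lambda_l}\sum_j\min\{(y_{l,j}-1)^2,1\}\Bigr).
\]

Each new graph is a hypersurface in the product of the previous graph with $\R$. Its second fundamental form in the total product is the orthogonal sum of its own and a restriction of the previous one. So $|\II|^2$ is at most the sum of all the terms $|\II_{v_i}|^2$. Now (a) follows from Lemma \ref{lem round} and \eqref{eq sums}.

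For nonnegative $y_j$ we have $\min_jy_j\ge\frac12-2\sum_j\min\{(y_j-1)^2,1\}$. Hence $g\ge(t/t_0)^{1/2}e^{-2D}g_1$, which gives (b).

Let $l_0$ be the first index with $t_{l_0}\ge\log^2t$. Put
\[
\Psi=\Psi_{l_0},\qquad\beta=\sum_{l_0\le l<k}\beta_l,\qquad U=\beta^{-1/2}\sum_{l_0\le l<k}\beta_lw_l.
\]
The radius of $\Psi$ is $O((\log\log t)^5)$, and $\beta\in[t/4,t]$ by \eqref{eq sums}. The map $U$ is an orthogonal projection of $v$, and $\beta^{-1/2}U$ is a convex combination of the $w_l$. By Lemma \ref{lem round} and the Cauchy--Schwarz inequality,
\[
|\beta^{-1/2}U-\Psi|\le8\sum_{l_0\le l<k}a_l\le16\sqrt{D/t_{l_0}}.
\]
This proves (c). \qed

\section{The quantitative localization theorem}

In this section, $t$ is large in terms of $\cB$, and the remaining data are those of Proposition \ref{prop expand}. We show that $-4\Delta+\Sc_g$ is positive away from a controlled number of balls, and that these balls carry the fundamental class.

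\subsection{Statement of the result}

Consider the distance function
\[
d(x,x')=\max\{d_0(x,x'),|U(x)-U(x')|\}.
\]
It is at most the Riemannian distance of $g$.

\begin{theorem}[Quantitative localization]\label{thm loc}
There are a constant $r_*=r_*(n)\ge1$ and a finite set $S\subset X$ such that:
\begin{itemize}
\item[(a)] $|\beta^{-1/2}U-\Psi|\le1/10$ on $S$;
\item[(b)] $\#S\le Ct^{n/2}\cW$, and every ball $B_{2R(t)}(x)$ contains at most $t^n$ points of $S$;
\item[(c)] $[X]_{r_*}$ is represented by an integral cycle in $P_{r_*}(S,d)$.
\end{itemize}
\end{theorem}

We will use the following theorem from \cite{OAIspectral}.

\begin{theorem}[OpenAI, 2026]\label{thm width}
For every $k\ge4$ there is a constant $\mathsf w_k$ with the following property. Let $Z$ be a complete connected Riemannian $k$-manifold without boundary, with $-4\Delta+\Sc\ge1$ as quadratic forms. Then $Z$ has a continuous map to a simplicial complex of dimension at most $k-2$, all of whose fibers have diameter at most $\mathsf w_k$.
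\end{theorem}

\subsection{Positivity away from a small set}

Let $\tau=\tr_gg_1\le n$, and define $\cH\ge0$ by $\cH^2=|\II|^2+K\tau$, for a large constant $K=K(\cB)$.

\begin{lemma}\label{lem sobolev}
We have $\Sc_g\ge-\cH^2$, and for all Lipschitz functions $\varphi$,
\[
\|\varphi\|^2_{L^{2n/(n-2)}(g)}\le C\int\bigl(|\nabla\varphi|^2+\cH^2\varphi^2\bigr)d\vol_g.
\]
\end{lemma}

\begin{proof}
The first claim follows from the Gauss equation, since $g_1$ is controlled. For the second, cover $X$ by charts of controlled size in which $g_1$ is within a factor $2$ of the Euclidean metric and has controlled Christoffel symbols. Over such a chart, the Euclidean second fundamental form of the graph is at most $C|\II|+C_\cB\tau$. So the Michael--Simon inequality \cite{MichaelSimon}, whose constant depends only on $n$, proves the claim for functions supported in one chart. Choose functions $\theta_a$ supported in these charts with $\sum_a\theta_a^2=1$ and $\sum_a|d\theta_a|^2_g\le C_\cB\tau$. Summing the inequalities for $\theta_a\varphi$, and enlarging $K$, gives the general case.
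\end{proof}

Define a measure and a set by
\[
\mu=t^{n/2}e^{-D/3}m,\qquad\Omega=\{x\in X:\mu(B^d_1(x))\ge c_0\},
\]
where $B_1^d(x)$ is the unit ball for $d$, and $c_0=c_0(n)>0$ is small.

\begin{lemma}\label{lem positive}
If a smooth function $r>0$ is sufficiently small on $\Omega$, then
\[
-4\Delta+\Sc_g+r^{-2}\ge1\quad\text{on }(X,g).
\]
\end{lemma}

\begin{proof}
Write $d\vol_g=t^{n/2}e^F\,dm$. By Proposition \ref{prop expand}(b), we have $K\tau\le D/3+1$ for large $t$. So part (a) of that proposition gives $\Sc(g,m)\ge\cH^2+2F+\frac23D-C$. Apply \eqref{eq form} to three quarters of the operator, and $\Sc_g\ge-\cH^2$ to the last quarter. Then
\[
-4\Delta+\Sc_g-1\ge-\Delta+\tfrac12\cH^2+\tfrac32F+\tfrac12D-C\ge-\Delta+\tfrac12\cH^2+C_1-V,
\]
where $V=(C+C_1-\frac32F-\frac12D)_+$, and $C_1=C_1(n)$ is chosen below. Where $V>0$ we have $e^F\le Ce^{-2V/3}e^{-D/3}$. Hence
\begin{equation}\label{eq V}
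\bigl(V^{2n/(n+2)}+V^n\bigr)d\vol_g\le C\,d\mu.
\end{equation}

Assume that $r^{-2}>\max V$ on $\Omega$, and suppose that $-\Delta+\frac12\cH^2+C_1-V+r^{-2}$ has a negative lowest eigenvalue. Let $\varphi>0$ be an eigenfunction with $\max\varphi=\varphi(x_0)=1$. Then $V(x_0)\ge r(x_0)^{-2}$, so $x_0\notin\Omega$.

Choose a controlled function $\Theta\colon X\to[0,1]$ with $\Theta(x_0)=0$, $\Theta=1$ outside $B_1(x_0)$, and $|d\Theta|_{g_0}\le2$. Let $b=\Theta+|U-U(x_0)|^2$. The mean curvature vector of the graph has length at most $\sqrt n\,\cH$. So on $\{b\le1\}$, if $K$ was chosen large enough,
\[
\Delta b\le2n+4\sqrt n\,\cH+C_\cB\tau\le\tfrac18\cH^2+C.
\]
Put $u=\varphi-\frac12-b$. Then $u\le u(x_0)=\frac12$. The set $\{u>0\}$ lies in $B_1^d(x_0)$, and $\varphi\ge\frac12$ on it. For large $C_1$ we obtain
\[
-\Delta u+\tfrac14\cH^2u\le V\quad\text{on }\{u>0\}.
\]
Test this with $(u-\kappa)_+$, for $\kappa\ge0$. By Lemma \ref{lem sobolev},
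\[
\|(u-\kappa)_+\|_{L^{2n/(n-2)}}\le C\|V\|_{L^{2n/(n+2)}(\{u>\kappa\})}.
\]
Let $a(\kappa)=\vol_g\{u>\kappa\}$. By \eqref{eq V} and H\"older's inequality,
\[
a(\tfrac14)\le Cc_0^{\frac{n+2}{n-2}},\qquad(\kappa'-\kappa)\,a(\kappa')^{\frac{n-2}{2n}}\le Cc_0^{1/n}a(\kappa)^{1/2}\quad(\kappa'>\kappa).
\]
For small $c_0$, De Giorgi iteration gives $a(1/3)=0$. This contradicts $u(x_0)=1/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm loc}}

Let $X'$ be the set where $|\beta^{-1/2}U-\Psi|\le1/10$. By Proposition \ref{prop expand}(c), we have $D\ge c\log^2t$ outside $X'$. Since $m$ is controlled, for large $t$ and all $x$,
\[
\mu(B_1^d(x)\setminus X')\le C_\cB t^{n/2}e^{-c\log^2t}<c_0.
\]
Choose a maximal disjoint family of balls $B_1^d(x)$ with $x\in\Omega$. Let $S$ consist of one point of $X'$ from each of them. Then (a) holds, and $\Omega$ lies within $d$-distance $3$ of $S$. We have $c_0\#S\le\mu(X)\le Ct^{n/2}\cW$. Similarly, a ball $B_{2R(t)}(x)$ contains at most $t^{n/2}e^{C_\cB R(t)}$ points of $S$. As $R(t)=o(\log t)$, this proves (b).

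To prove (c), we build a closed manifold to which Theorem \ref{thm width} applies. Let $\mathsf w=\mathsf w_{n+2}+1$. Choose $r>0$ as in Lemma \ref{lem positive}, with $|dr|_g^2\le1/2$, such that $r>\mathsf w$ at all points at $g$-distance at least $2\mathsf w+2$ from $\Omega$. Consider
\[
Z=X\times S^2,\qquad g_Z=g+r^2g_{S^2}.
\]
Its scalar curvature is $\Sc_g+2(1-|dr|^2)r^{-2}-4\Delta r/r$. So for a function $\rho$ on $X$, the quadratic form of $-4\Delta+\Sc$ on $Z$ takes on $\rho/r$ the value
\[
4\pi\int_X\Bigl(4|\nabla\rho|^2+\bigl(\Sc_g+2(1-|dr|^2)r^{-2}\bigr)\rho^2\Bigr)d\vol_g.
\]
The lowest eigenfunction on $Z$ is invariant under rotations of $S^2$. Hence Lemma \ref{lem positive} gives $-4\Delta+\Sc\ge1$ on $Z$. By Theorem \ref{thm width}, $Z$ maps to a complex of dimension at most $n$, with fibers of diameter at most $\mathsf w-1$.

Let $\iota$ be an isometric embedding of $(X,d)$ into a Banach space $E$. Define
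\[
\Phi\colon Z\to E\times\R^3,\qquad\Phi(x,\omega)=(\iota(x),r(x)\omega).
\]
Both components are $1$-Lipschitz. Subdivide the complex finely, send each vertex to the image of a point in a nearby fiber, and extend linearly. This gives a map $\Phi'$ that factors through an $n$-dimensional complex, and whose components differ from those of $\Phi$ by less than $\mathsf w$.

Let $\mathcal X\subset E$ be the open $\mathsf w$-neighborhood of $\iota(X)$, and $\mathcal A\subset E$ the open $(3\mathsf w+5)$-neighborhood of $\iota(S)$. If $r(x)>\mathsf w$, the segment from $\Phi(x,\omega)$ to $\Phi'(x,\omega)$ lies in $\mathcal X\times(\R^3\setminus0)$. Otherwise it lies in $\mathcal A\times\R^3$. Therefore $\Phi_*[Z]$ vanishes in
\[
H_{n+2}\bigl(\mathcal X\times(\R^3\setminus0)\cup\mathcal A\times\R^3,\ \mathcal A\times\R^3\bigr)\cong H_{n+2}\bigl((\mathcal X,\mathcal X\cap\mathcal A)\times(\R^3\setminus0)\bigr),
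\]
where the isomorphism is excision. On the right, this class is $\iota_*[X]\times[S^2]$. By the K\"unneth theorem, $\iota_*[X]$ is homologous in $\mathcal X$ to an integral cycle in $\mathcal X\cap\mathcal A$.

Subdivide the chains involved into simplices of diameter at most $1$. Move each vertex in $\mathcal A$ to a nearest point of $\iota(S)$, and every other vertex to a nearest point of $\iota(X)$. No vertex moves by more than $3\mathsf w+5$. This proves (c), with $r_*=6\mathsf w+11$. \qed

\section{Proofs of the main results}\label{sec proofs}

We now prove Theorems \ref{thm cycle} and \ref{thm main}, and then give examples concerning their hypotheses.

\subsection{Proof of Theorem \ref{thm cycle}}

We use correlated sampling, which goes back to \cite{Broder,KleinbergTardos}. Take a sequence of independent, uniformly distributed points of $I\times[0,1]$. For a probability vector $p$ on $I$, let $\ell(p)\in I$ be the first coordinate of the first of these points that lies in $A_p=\{(i,y):y<p_i\}$.

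\begin{lemma}\label{lem sampling}
Let $p^0,\dots,p^n$ be probability vectors with $\|p^a-p^b\|_1\le\varepsilon_b$ whenever $a<b$. Then $\ell(p^0),\dots,\ell(p^n)$ are distinct with probability at most $(n+1)!\,\varepsilon_1\cdots\varepsilon_n$.
\end{lemma}

\begin{proof}
We use induction on $n$. Give $I\times[0,1]$ the product of counting measure and Lebesgue measure, so that each $A_p$ has measure $1$. If the labels are distinct, then the first point in $\bigcup_aA_{p^a}$ lies in only one set $A_{p^a}$. This has probability at most $\varepsilon_a$ for a given $a\ge1$, and at most $\varepsilon_1$ for $a=0$. The other $n$ labels are then determined by the later points, which are independent of this event. By induction, each $a$ contributes at most $n!\,\varepsilon_1\cdots\varepsilon_n$.
\end{proof}

Fix a large $t=t(\cB)$, let $S$ be as in Theorem \ref{thm loc}, and write $R'=R(t)$. For $x,x'\in S$, put $|x-x'|=|U(x)-U(x')|$. If $|x-x'|\le\sqrt\beta$, then $|\Psi(x)-\Psi(x')|\le6/5<\sqrt2$. These two unit vectors are then not orthogonal, so
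\begin{equation}\label{eq local}
|x-x'|\le\sqrt\beta\quad\Longrightarrow\quad d_0(x,x')\le2R'.
\end{equation}

\emph{Probability vectors.} For $x\in S$, let $w=\beta^{-1/2}U(x)$. Let $\|w\|_i$ be the norm of the restriction of $w$ to $I\cap B_{2R'}(i)$, and put
\[
\hat w_i=\bigl(1-\zeta(4\|w\|_i-1)\bigr)w_i,\qquad p_i(x)=\hat w_i^2/|\hat w|^2.
\]
By Theorem \ref{thm loc}(a), we have $\hat w_i=w_i$ if $d_0(i,x)\le R'$, and $\hat w_i=0$ if $d_0(i,x)>3R'$. In particular $|\hat w|\ge9/10$. Each $\|w\|_i$ is a $1$-Lipschitz function of $w$, and $|w|\le11/10$. Hence
\begin{equation}\label{eq lip}
\|p(x)-p(x')\|_1\le C\beta^{-1/2}|x-x'|.
\end{equation}

\emph{An optimal cover.} The vertex degrees of $P_{r_*}(S,d)$ have no dimensional bound, so we first merge dense clusters. We use an optimal cover, as in \cite{LLNR}, and random radii, as in \cite{CKR}. Cover $S$ by balls for $|\cdot-\cdot|$, with centers $x_j\in S$ and radii $r_j\in[r_*,\sqrt\beta]$, so that $\sum_j(r_j/r_*)^{8n}$ is minimal. This sum is at most $\#S$.

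By \eqref{eq local} and Theorem \ref{thm loc}(b), each ball contains at most $t^n$ points. It could be replaced by that many balls of radius $r_*$. So $r_j\le r_*t^{1/8}\le\sqrt\beta/6$. Order the indices so that the radii are nondecreasing. Write $i\prec j$ if $i<j$ and $|x_i-x_j|\le5r_j$. The balls with $i\prec j$ could be replaced by one ball of radius $6r_j$. So
\begin{equation}\label{eq packing}
\sum_{i\prec j}r_i^{8n}\le(6r_j)^{8n}.
\end{equation}

\emph{The random map.} Choose $\varrho_j\in[r_j,2r_j]$ uniformly, independently of each other and of $\ell$. For $x\in S$, let $j(x)$ be the largest $j$ with $|x-x_j|\le\varrho_j$. Define
\[
\pi\colon S\to I\subset X,\qquad\pi(x)=\ell\bigl(p(x_{j(x)})\bigr).
\]
By \eqref{eq local}, $d_0(x,\pi(x))\le5R'$. Let $R=10R'+r_*$, which depends only on $\cB$. Then $\pi$ defines a simplicial map $P_{r_*}(S,d)\to P_R(X)$ that is contiguous to the inclusion. So it sends the cycle of Theorem \ref{thm loc}(c) to a representative of $[X]_R$. It remains to count the nondegenerate $n$-simplices in its image.

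Such a simplex is determined by distinct indices $j_0<\dots<j_n$, which are the values of $j(\cdot)$ on a simplex of $P_{r_*}(S,d)$. They satisfy $j_a\prec j_b$ for all $a<b$. Let $x$ be the vertex with $j(x)=j_0$. For $b\ge1$ we have $|x-x_{j_b}|-r_*\le\varrho_{j_b}<|x-x_{j_b}|$, and hence
\[
\bigl|\varrho_{j_b}-|x_{j_0}-x_{j_b}|\bigr|\le3r_{j_0}.
\]
For given indices, these conditions hold with probability at most $\prod_{b\ge1}6r_{j_0}/r_{j_b}$. By Lemma \ref{lem sampling} and \eqref{eq lip}, the labels are distinct with probability at most $C\beta^{-n/2}\prod_{b\ge1}r_{j_b}$. The two events are independent. Applying \eqref{eq packing} $n$ times, we find that the expected number of simplices is at most
\[
C\beta^{-n/2}\sum_{j_0\prec\dots\prec j_n}r_{j_0}^n\le C\beta^{-n/2}\sum_jr_j^{8n}\le C\beta^{-n/2}\,\#S\le C\cW.
\]
Some outcome does at least as well as the expectation. \qed

\subsection{Proof of Theorem \ref{thm main}}

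Let $\varepsilon>0$. Choose a smooth function $V>\Sc_g^-$ with $\int V^{n/2}d\vol_g\le\mathcal E+\varepsilon$. Using constant sub- and supersolutions, solve
\[
-\tfrac{4(n-1)}{n-2}\Delta\varphi-V\varphi+\varphi^{\frac{n+2}{n-2}}=0,\qquad\varphi>0.
\]
Then $g_0=\varphi^{4/(n-2)}g$ has $\Sc_{g_0}\ge-1$. Testing with $\varphi$ gives $\vol(M,g_0)\le\int V\varphi^2d\vol_g$. So $\vol(M,g_0)\le\mathcal E+\varepsilon$ by H\"older's inequality.

\emph{Part 1.} Let $\cB$ consist of the connected finite covers of $(M,g_0)$. Take $R$ from Theorem \ref{thm cycle}, and $\ell=3R$. For $X$ as in the statement, $[X]_R$ is represented by a cycle $z$ on a subcomplex $Y\subset P_R(X)$ with at most $C(\mathcal E+\varepsilon)N$ simplices of all dimensions.

Send the edges of $P_R(X)$ to minimizing geodesics. This map extends over the triangles by the choice of $\ell$, and over the higher simplices because $X$ is aspherical. On a fine triangulation of $X$ it is homotopic to the identity. We thus obtain a map $F\colon Y\to X$ with $F_*z=[X]$.

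For every cohomology class $\alpha$ on $X$ we have $F_*(F^*\alpha\cap z)=\alpha\cap[X]$. By Poincar\'e duality, $H_*(X)$ is therefore a direct summand of $H_*(Y)$, with coefficients in $\Z$ or in $\F$. The dimension of $H_*(Y;\F)$ is at most the number of simplices of $Y$. The columns of the boundary matrices of $Y$ have length at most $\sqrt{n+1}$. So Hadamard's inequality bounds $\log|\tors H_*(Y;\Z)|$ by $\frac12\log(n+1)$ times the number of simplices, as in \cite{Soule}. This proves part 1.

\emph{Part 2.} After passing to a double cover, we may assume that $M$ is oriented. If $\pi_1(M)$ is residually finite, the claim follows from part 1 and L\"uck's approximation theorem \cite{Lueck}.

In general, fix a smooth triangulation $T$ of $M$. Sofic approximations of $\pi_1(M)$ give finite complexes $T_j$, and locally injective simplicial maps $T_j\to T$ with $N_j$ vertices over each vertex. For each $r$, all but $o(N_j)$ vertices have an $r$-ball that is isomorphic over $T$ to an $r$-ball in the universal cover. The approximation theorem for sofic groups \cite{ElekSzabo,Elek} states that $b_k(T_j;\R)/N_j\to b_k^{(2)}(M)$.

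The triangulation gives a handle decomposition of $M$, with one handle for each simplex. Glue copies of these handles according to $T_j$, round the corners, and let $X_j$ be the double of the resulting compact manifold. Only finitely many local configurations occur. So the $X_j$ carry metrics and triangulations of uniformly bounded geometry, which agree with $g_0$ and with two copies of $T_j$ outside $o(N_j)$ simplices. In particular,
\[
b_k(X_j;\R)=2N_jb_k^{(2)}(M)+o(N_j).
\]
Apply Theorem \ref{thm cycle} to the components of the $X_j$. For a fixed $R$, it gives cycles $z_j$ representing $[X_j]_R$, on complexes $Y_j$ with at most $C(\mathcal E+\varepsilon)N_j+o(N_j)$ simplices.

The universal cover of $M$ is uniformly contractible. So we can map the $(n+1)$-skeleton of $P_R(X_j)$ to $X_j$ as in part 1, with uniformly bounded displacement, away from those points at which a ball of some fixed radius differs from a ball in the universal cover. Let $E_j\subset X_j$ be a subcomplex forming a large fixed neighborhood of these points. It has $o(N_j)$ simplices. Collapsing it, we get a map $Y_j\to X_j/E_j$ that sends $z_j$ to the image of $[X_j]$.

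The cup product pairing on $H^*(X_j,E_j;\R)$ therefore factors through $H^*(Y_j;\R)$. By Poincar\'e duality, its rank is at least $\sum_kb_k(X_j;\R)-o(N_j)$. Dividing by $N_j$, and letting $j\to\infty$ and then $\varepsilon\to0$, completes the proof. \qed

\subsection{Necessity of asphericity and of large covers}

Asphericity cannot be omitted from Theorem \ref{thm main}. The connected sum of $k$ copies of $S^1\times S^{n-1}$ has a metric of positive scalar curvature, while its first $L^2$-Betti number is $k-1$.

The restriction to large covers is also needed. Let $M=\Sigma\times T^{n-2}$, where $\Sigma$ is a closed oriented hyperbolic surface. Shrinking the torus makes $\mathcal E$ arbitrarily small, while $b_1(M)$ stays fixed. So the inequality in part 1 can fail for $X=M$, and the length $\ell$ cannot be dispensed with.

\end{document}
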